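\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Orthogonal drawings of planar graphs on grids of nearly optimal area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar graph with $n$ vertices and maximum degree at most 4 has an orthogonal grid drawing, with crossings allowed, of area $O(n\log n\log\log n)$. This improves the bound $O(n\log^2n)$ obtained by Leiserson and by Valiant in 1980--81. It is optimal up to the factor $\log\log n$, by a lower bound of Leighton.

The drawing is built in two stages. A circle packing is used to embed the graph in a hierarchy of square meshes of linear total size. The hierarchy is then drawn recursively, and cutting a mesh into quadrants costs space in proportion to the imbalance between the quadrants, rather than to the number of edges cut.

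The same bound follows for graphs of maximum degree 4 in any proper minor-closed class.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An \emph{orthogonal drawing} of a graph places the vertices at distinct points of a grid, and represents each edge by a path of the grid which avoids the other vertices. Two paths may meet only at a common end or at a \emph{crossing}, where both go straight. Such drawings exist for the graphs of maximum degree at most 4, and the first measure of their quality is the area of the grid.

For planar graphs one often forbids crossings, and many algorithms then achieve a grid of size $O(n)\times O(n)$ for $n$ vertices; see \cite{BF,BK,He}. Bernardi, Fusy and Liang \cite{BFL} have shown that several of them are instances of one construction based on grand-Schnyder woods, and have given ways of shrinking the grid. Without crossings, however, quadratic area is necessary in the worst case \cite{Val}. With crossings, the area can be made almost linear. This article is about how small it can be.

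\subsection{A new bound on the grid size}

\begin{thm}\label{thm:main}
There is a constant $C$ such that every simple planar graph with $n\geq 16$ vertices and maximum degree at most 4 has an orthogonal drawing in a square grid of area at most $Cn\log n\log\log n$.
\end{thm}

Some planar graphs of maximum degree 4 require area $\Omega(n\log n)$, as we recall below. Theorem~\ref{thm:main} therefore shows that the worst-case area is $n(\log n)^{1+o(1)}$. We do not know whether the factor $\log\log n$ can be removed. We also make no claim about the number of bends. The only external result used in the proof is the circle packing theorem.

\subsection{A review of the classical bounds}

Leiserson \cite{Leis} and Valiant \cite{Val} proved independently that area $O(n\log^2n)$ suffices. They cut the graph with the separator theorem \cite{LT}, draw the parts recursively, and restore each cut edge by inserting a few rows and columns. The side of the grid then obeys the recurrence $S(n)=2S(n/4)+O(\sqrt n)$.

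Leighton \cite{Lei} proved that a planar graph of maximum degree 4, the \emph{tree of meshes}, requires area $\Omega(n\log n)$. He also constructed non-planar graphs with hereditary separators of size $O(\sqrt n)$ which require area $\Omega(n\log^2 n)$. Thus separator bounds alone cannot give a better result. Closing the gap for planar graphs is one of the problems left open by the layout theory of that period \cite{BL,Lei}, and to our knowledge neither bound had been improved since.

Our proof borrows several known ideas. The insertion of rows and columns comes from \cite{Leis,Val}, and the use of a tree of meshes as an intermediate host comes from Bhatt and Leighton \cite{BL}. Cuts are obtained from a circle packing as in Miller, Teng, Thurston and Vavasis \cite{MTTV}, in the simple form given by Har-Peled \cite{HP}. The blocks of Section~\ref{sec:blocks} form a Calder\'on--Zygmund decomposition with Whitney's regularization \cite{Stein}. Moving the cuts of a dyadic partition by small relative amounts is reminiscent of the matching argument of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}.

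\subsection{Outline of the article}

Roughly speaking, a balanced recursive decomposition whose steps cut $k_1,k_2,\ldots$ edges gives a drawing of area $O((n+\sum k_i^2)\log n)$. The sum $\sum k_i^2$ can be of order $n\log n$, and the square grid is an example. But the quadrants of a square grid fit together without any rerouting. We show that every planar graph is covered by square meshes of linear total size, and that a cut through a mesh need only be paid for to the extent that the two sides carry unequal loads. This brings the sum down to $O(n\log\log n)$.

In Section~\ref{sec:structures} we define \emph{mesh networks} and reduce Theorem~\ref{thm:main} to two statements about them. In Section~\ref{sec:embedding} we embed planar graphs in mesh networks of linear size. In Section~\ref{sec:drawing} we draw mesh networks. Section~\ref{sec:remarks} deals with non-planar graphs and with the remaining gap. Logarithms are natural throughout.

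\section{Combinatorial structures}\label{sec:structures}

\subsection{Embeddings of bounded congestion}

The \emph{$w\times h$ grid} has vertex set $\{1,\ldots,w\}\times\{1,\ldots,h\}$ and area $wh$. An \emph{embedding} of a graph $G$ in a graph $H$ maps vertices to vertices, and each edge to a path joining the images of its ends. It has \emph{congestion at most $\gamma$} if each vertex of $H$ receives at most $\gamma$ vertices, and each edge of $H$ lies on at most $\gamma$ paths. Embeddings can be composed, and the bounds on their congestions multiply.

\begin{lemma}\label{lem:scaling}
For every $\gamma$ there is a constant $T$ with the following property. If a graph of maximum degree at most 4 embeds in the $w\times h$ grid with congestion at most $\gamma$, then it has an orthogonal drawing in the $Tw\times Th$ grid.
\end{lemma}

\begin{proof}
Replace each grid point by a unit square cell. On each side shared by two cells, mark $\gamma$ equally spaced interior points, and give distinct marks to the paths which use the corresponding grid edge. Inside a cell we must draw at most $\gamma$ vertices of degree at most 4, and a bounded number of connections whose ends are vertices or marks. There are finitely many such problems. As crossings are allowed, each has an orthogonal solution with rational coordinates. It remains to scale by a common denominator.
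\end{proof}

\subsection{Mesh networks}

A \emph{mesh} of side $c$ is a $c\times c$ grid, where $c$ is a power of 2. Its \emph{dyadic boxes} are the mesh itself, its four quadrants, their quadrants, and so on.

\begin{definition}\label{def:network}
Let $\beta$ be a positive integer. A non-empty \emph{$\beta$-network} $\cN$ is a graph, possibly with multiple edges, made of the following parts.
\begin{itemize}
\item[(N0)] A mesh of some side $c$, partitioned into dyadic boxes called \emph{blocks}.
\item[(N1)] For each block $B$, a $\beta$-network $\cN_B$, and at most $\beta s$ \emph{block links} joining $B$ to $\cN_B$, where $s$ is the side of $B$.
\item[(N2)] Two further $\beta$-networks $\cN'$ and $\cN''$.
\item[(N3)] At most $\beta c$ \emph{free links}, joining arbitrary vertices of $\cN$.
\end{itemize}
The networks $\cN_B,\cN',\cN''$ are the \emph{children} of $\cN$. They may be empty, and they are disjoint from each other and from the mesh. We require that $\cN$ has maximum degree at most $\beta$, and that each descendant $\beta$ generations below $\cN$ has at most half of the vertices of $\cN$.
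\end{definition}

\begin{thm}\label{thm:embedding}
There is a constant $\beta$ such that every simple planar graph with $n$ vertices and maximum degree at most 4 embeds, with congestion at most $\beta$, in a $\beta$-network with at most $\beta n$ vertices.
\end{thm}

\begin{thm}\label{thm:drawing}
For every $\beta$ there is a constant $C$ such that, for $N\geq 16$, every $\beta$-network with at most $N$ vertices embeds with congestion at most $C$ in a square grid of area at most $CN\log N\log\log N$.
\end{thm}

Theorem~\ref{thm:main} follows by composing these two embeddings and applying Lemma~\ref{lem:scaling}.

\section{Embedding planar graphs in mesh networks}\label{sec:embedding}

In this section we prove Theorem~\ref{thm:embedding}. Let $G$ be a simple planar graph of maximum degree at most 4. The construction depends on a small constant $\theta\leq 1/16$, to be fixed in Section~\ref{sec:size}. Until then, the constants in $O(\cdot)$ are absolute and do not depend on $\theta$.

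\subsection{Circle packings and cuts}

By Koebe's theorem \cite{Koebe}, there are discs $D_v$ with disjoint interiors, one for each vertex $v$, such that the discs of adjacent vertices are tangent. Let $p_v$ be the center of $D_v$ and $r_v$ its radius. We identify an edge $uv$ with the segment $p_up_v\subset D_u\cup D_v$.

Squares are axis-parallel, and distances are measured in the $\ell^\infty$ norm. We write $Q^{t}$ for the closed $t$-neighborhood of a square $Q$. We use two elementary facts.
\begin{itemize}
\item[(P1)] A square of side $O(s)$ meets $O(1)$ discs of radius at least $s$.
\item[(P2)] A disc of radius $r$ meets the boundary of $Q^t$ for a set of values of $t$ of length at most $2r$.
\end{itemize}
For (P1), note that each such disc contains a disc of radius $s$ within distance $2s$ of the square, and compare areas.

For a set of vertices $X$ and a closed square $Q$ of side $s>0$, let
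$$\rho(X,Q)=\frac1s\sum_{v\in X,\ p_v\in Q}\min(r_v,s),\qquad \rho(X)=\sup_Q\rho(X,Q).$$
The function $\rho$ is monotone and subadditive in $X$. It is invariant under scaling, and $1\leq\rho(X)\leq|X|$ when $X$ is non-empty.

\begin{lemma}\label{lem:cuts}
Let $X$ be a non-empty set of vertices.
\begin{itemize}
\item[(a)] For every square $Q$ of side $s$ there is $t\in(0,s/2)$ such that the boundary of $Q^t$ contains no center and meets $O(\rho(X))$ edges of $G[X]$.
\item[(b)] If $|X|\geq2$, then $X$ has a partition into two sets of size at most $0.9|X|$, joined by $O(\rho(X))$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider the discs of $X$ which meet $Q^{s/2}$. By (P1), only $O(1)$ of them have radius at least $s$. The others have their centers in a square of side $4s$, so their radii sum to at most $4s\rho(X)$. By (P2), the boundary of $Q^t$ meets $O(\rho(X))$ discs on average over $t$. Each disc accounts for at most 4 edges.

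(b) If $|X|\leq10$, split off one vertex. Otherwise let $Q$ be a smallest square containing at least $|X|/10$ centers of $X$, and take $Q^t$ as in (a). This square is covered by nine squares smaller than $Q$. Hence it contains between $0.1|X|$ and $0.9|X|$ centers of $X$.
\end{proof}

\subsection{Blocks and clusters}\label{sec:blocks}

Let $X$ be a set of at least two vertices, and write $\rho=\rho(X)$. Take a partition $X=A\cup X''$ as in Lemma~\ref{lem:cuts}(b), with the names chosen so that $\rho(A)\geq\rho/2$. Take a square $Q$ with $\rho(A,Q)\geq\rho/4$, and let $Q^t$ be given by Lemma~\ref{lem:cuts}(a). Let $X_0$ be the set of vertices of $A$ with center in $Q^t$, and let $X'=A\setminus X_0$. There are $O(\rho)$ edges between the three sets $X_0,X',X''$.

Let $c$ be the power of 2 such that $\rho/\theta\leq c<2\rho/\theta$. Translate and scale the packing so that $Q^t=[0,c]^2$. For a region $Z$ of the plane, let
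$$\mu(Z)=\sum_{v\in X_0,\ p_v\in Z}\min(r_v,c).$$
Since $Q$ has side at least $c/2$, we have
\begin{equation}\label{eq:mass}
c\rho/8\leq\mu([0,c]^2)\leq c\rho\leq\theta c^2.
\end{equation}

Consider the half-open dyadic squares of $[0,c)^2$ of side at least 1, and write $s(Z)$ for the side of $Z$. Such a square is \emph{dense} if $\mu(Z)>s(Z)^2$. Define
$$\sigma(x)=\max\Big(1,\ \max_{Z\text{ dense}}\big(s(Z)-\dist(x,Z)/10\big)\Big).$$
This function is $1/10$-Lipschitz, and $\sigma\leq c/4$ by \eqref{eq:mass}. The \emph{blocks} are the maximal dyadic squares $W$ on which $\sigma\geq s(W)$. They partition $[0,c)^2$.

\begin{lemma}\label{lem:blocks}
\begin{itemize}
\item[(a)] If the distance between two blocks is at most four times the larger of their sides, then their sides are within a factor 2 of each other.
\item[(b)] Every block $W$ of side $s$ satisfies $\mu(W^{4s})=O(s^2)$.
\item[(c)] The blocks of side at least 2 have total area $O(\theta c^2)$.
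\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ be a block of side $s$. The parent of $W$ contains a point where $\sigma<2s$. Hence $s\leq\sigma<2.2s$ on $W$, and $0.6s\leq\sigma<2.6s$ on $W^{4s}$. A block meeting $W^{4s}$ therefore has side between $0.6s/2.2$ and $2.6s$. Sides are powers of 2, so (a) follows.

A dense square $Z$ meeting $W^{4s}$ has $s(Z)<2.6s$, because $\sigma\geq s(Z)$ on $Z$. So the dyadic squares of side $4s$ which meet $W^{4s}$ are not dense. There are at most 16 of them, which gives (b).

A point where $\sigma\geq2$ lies in $Z^{10s(Z)}$ for some maximal dense square $Z$. The maximal dense squares are disjoint, so their total area is at most $\theta c^2$ by \eqref{eq:mass}. This gives (c).
\end{proof}

By (a), each square $W^{4s(W)}$ meets $O(1)$ blocks, and each point lies in $O(1)$ of these squares.

For $v\in X_0$, let $s_v$ be the side of the block containing $p_v$. We call $v$ and its disc \emph{large} if $r_v>s_v/8$, and \emph{small} otherwise. Suppose that $D_v$ meets $W^{3s}$, where $W$ is a block of side $s$. We claim that
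\begin{equation}\label{eq:radii}
r_v\leq s/4\ \text{ if $v$ is small},\qquad r_v>s/16\ \text{ if $v$ is large}.
\end{equation}
If $v$ is small or if $r_v\leq s$, then the block of $p_v$ is within distance $r_v+3s\leq4\max(s,s_v)$ of $W$, and Lemma~\ref{lem:blocks}(a) gives the claim. In the remaining case it is obvious.

Consequently $O(1)$ large discs meet $W^{3s}$, by (P1). The small discs meeting $W^{3s}$ have total radius $O(s^2)$, by Lemma~\ref{lem:blocks}(b). By (P2), we can therefore choose a square $W^*$ between $W$ and $W^{s/2}$ whose boundary meets $O(s)$ small discs.

Order the blocks arbitrarily, and assign each small vertex $v$ to the first block $W$ such that $p_v\in W^*$. The \emph{cluster} $X_W$ is the set of vertices assigned to $W$. An edge of $G[X_0]$ is \emph{exposed} if its ends are not in a common cluster.

\begin{lemma}\label{lem:exposed}
For every block $W$ of side $s$, the square $W^s$ meets $O(s)$ exposed edges.
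\end{lemma}

\begin{proof}
Let $uv$ be such an edge, and suppose that $D_u$ meets $W^s$. If $u$ is small, then $D_u\subset W^{3s/2}$ by \eqref{eq:radii}, so $D_v$ meets $W^{3s/2}$. It follows that $O(1)$ of these edges have a large end.

Suppose that both ends are small, so that $D_u\cup D_v\subset W^{2s}$. Let $W_1$ be the earlier of the two blocks to which they are assigned. Exactly one of $p_u,p_v$ lies in $W_1^*$, so one of the two discs meets the boundary of $W_1^*$. The distance from $W_1$ to $W$ is at most $2s+s(W_1)/2$. By Lemma~\ref{lem:blocks}(a), we have $s(W_1)\leq2s$ and there are $O(1)$ choices for $W_1$. For each of them there are $O(s)$ choices for the disc.
\end{proof}

\subsection{Construction of the network}

We define recursively a network $\cN(X)$ and an embedding of $G[X]$ in it. If $|X|\leq1$, the network is empty or is a mesh of side 1. Otherwise, with the notation above, the mesh of $\cN(X)$ has side $c$. Its vertices are the unit squares of $[0,c)^2$, and its blocks are those of Section~\ref{sec:blocks}. The children are $\cN_W=\cN(X_W)$, $\cN'=\cN(X')$ and $\cN''=\cN(X'')$. Each of these sets has at most $0.9|X|$ vertices.

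Each large vertex is mapped to a corner of the block containing its center, so a block receives $O(1)$ vertices. The other vertices, and the edges inside the sets $X_W$, $X'$ and $X''$, are embedded recursively. For each of the $O(\rho)=O(c)$ edges between $X_0,X',X''$, we create a free link between the images of its ends.

It remains to route the exposed edges. For each block $W$ of side $s$, give to every exposed edge meeting $W^s$ a vertex on the diagonal of $W$. By Lemma~\ref{lem:exposed}, we can use each of these vertices $O(1)$ times. Let the \emph{home} of a vertex be the block to which it is assigned if it is small, and the block containing its center if it is large.

For an exposed edge $uv$, list the home of $u$, then the blocks met by the segment $p_up_v$ in order, and then the home of $v$. Join the diagonal vertices given to $uv$ in consecutive blocks of this list, following the row of the first vertex and then the column of the second. By Lemma~\ref{lem:blocks}(a), this path stays in $W^{4s(W)}$ for both of the blocks $W$ concerned. A mesh edge lies in $O(1)$ such squares, and each block has at most one diagonal vertex in a given row or column. Hence each mesh edge is used $O(1)$ times.

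If the end $u$ is small, we complete the route by a new block link, from the diagonal vertex in the home of $u$ to the image of $u$. This creates $O(s)$ links for a block of side $s$. If $u$ is large, we complete the route by a path inside its home, which happens $O(1)$ times for each block.

The embedding has congestion $O(1)$, because different recursive calls use different meshes and links. The network has maximum degree $O(1)$. Indeed, a mesh vertex has $O(1)$ links as a diagonal vertex, and at most 4 links for each vertex of $G$ mapped to it.

\subsection{Bound on the network size}\label{sec:size}

\begin{lemma}\label{lem:size}
If the constant $\theta$ is small enough, then $\cN(X)$ has $\Theta(|X|)$ vertices.
\end{lemma}

\begin{proof}
The lower bound holds since the congestion is bounded. For the upper bound, let $|X|\geq2$, and let $\nu(X)$ be the number of large vertices plus the number of non-empty clusters. We estimate $\mu([0,c]^2)$ in three parts.

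For $v\in X_0$, the discs of center $p_v$ and radius $\min(r_v,c)$ have disjoint interiors and lie in a square of side $3c$. By the Cauchy--Schwarz inequality, the large vertices contribute $O(c\sqrt{\nu(X)})$.

The cluster of a block of side 1 contributes $O(1)$, by Lemma~\ref{lem:blocks}(b). The number of non-empty clusters of this kind is at most $\min(\nu(X),c^2)\leq c\sqrt{\nu(X)}$.

The cluster of any other block $W$ contributes at most $2s(W)\rho(X_W)$, as its centers lie in $W^*$ and its radii are at most $s(W)/4$. By Lemma~\ref{lem:blocks}(c) and the Cauchy--Schwarz inequality, these clusters contribute $O\big(c\sqrt{\theta\sum_W\rho(X_W)^2}\big)$ in total.

Comparing with the lower bound in \eqref{eq:mass}, we get an absolute constant $C_0\geq1$ such that
\begin{equation}\label{eq:contraction}
\rho(X)^2\leq C_0\,\nu(X)+C_0\,\theta\sum_W\rho(X_W)^2.
\end{equation}
This also holds for $|X|=1$, with $\nu(X)=1$ and an empty sum. We now fix $\theta$ so that $C_0\theta\leq1/2$.

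Let $\mathcal F$ be the family of non-empty sets occurring in the recursion started at $X$. The children of a set are disjoint proper subsets of it, so $|\mathcal F|\leq2|X|$. Each vertex is large for at most one set of $\mathcal F$, so $\sum_{Y\in\mathcal F}\nu(Y)\leq3|X|$. Summing \eqref{eq:contraction} over $\mathcal F$ gives $\sum_{Y\in\mathcal F}\rho(Y)^2\leq6C_0|X|$. The mesh of $Y$ has at most $4\rho(Y)^2/\theta^2$ vertices, and the lemma follows.
\end{proof}

A set occurring $j$ generations below $X$ has at most $0.9^j|X|$ vertices. By Lemma~\ref{lem:size}, the last requirement of Definition~\ref{def:network} therefore holds once $\beta$ is a large enough constant. This completes the proof of Theorem~\ref{thm:embedding}.

\section{Grid drawing of mesh networks}\label{sec:drawing}

In this section we prove Theorem~\ref{thm:drawing}. We fix a $\beta$-network $\cN$ with at most $N$ vertices, and set $L=\log N$ and $\ell=\log L$. Note that $\ell\geq1$.

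\subsection{Decomposition into pieces}\label{sec:pieces}

We use two kinds of subgraphs of $\cN$, called \emph{objects}.
\begin{itemize}
\item A \emph{closed object} is $\cN$ or a non-empty descendant of $\cN$.
\item A \emph{box} is a dyadic box of one of the meshes which is a union of blocks, together with the networks $\cN_B$ and the block links of these blocks. It is \emph{terminal} if it has only one block.
\end{itemize}
The \emph{side} of an object is the side of its mesh or of its dyadic box. A box of side $c$ has at least $c^2$ vertices. A non-terminal box with $m$ vertices has four quadrants, which are boxes. If they have $m_1,\ldots,m_4$ vertices, its \emph{imbalance} is
$$\eps=\max_i\,|4m_i/m-1|.$$

To each object of side $c$ we can apply one operation, which replaces it by other objects.
\begin{itemize}
\item We \emph{open} a closed object by deleting its free links. This leaves a box of side $c$ and at most two closed objects.
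\item We \emph{split} a non-terminal box by deleting the $2c$ mesh edges between its quadrants.
\item We \emph{erase} a terminal box by deleting the $c^2$ vertices of its block. This leaves at most one closed object.
\end{itemize}

A \emph{piece} is a non-empty disjoint union of objects, with no edges between them. We let $c(Y)$ be the side of the piece $Y$ if $Y$ is a single box, and $c(Y)=0$ otherwise. A piece is \emph{regular} if it is a single non-terminal box of imbalance at most $\eps_0=1/1000$.

We now define the \emph{parts} $Y_i$ and the \emph{cost} $k$ of a piece $Y$ with $m\geq2$ vertices. If $Y$ is regular, with side $c$ and imbalance $\eps$, then its parts are its four quadrants, and
$$k=1+c\,\eps.$$

Suppose that $Y$ is irregular. As long as some object has more than $0.9m$ vertices, apply the operation to that object. If at most $0.95m$ vertices remain at the end, they form the only part, and there is no part if nothing remains. Otherwise list the objects by decreasing size. Let $Y_1$ be the shortest initial segment of the list having at least $0.05m$ vertices, and let $Y_2$ be the rest. Both parts then have between $0.05m$ and $0.95m$ vertices. The cost $k$ is the sum of the sides of the objects operated on, plus $\sum_ic(Y_i)$.

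In the irregular case, each object operated on is produced by the previous operation. The objects opened thus form a chain of successive children, each with more than $0.9m$ and at most $m$ vertices. By Definition~\ref{def:network}, there are at most $\beta$ of them. Let $c_1,c_2,\ldots$ be their sides. Let $c_0$ be the side of the first object operated on if this object is a box, and let $c_0=0$ in all other cases. Within one mesh the side is halved at each split, so $k\leq3\sum_{j\geq0}c_j+\sum_ic(Y_i)$. Therefore
\begin{equation}\label{eq:cost}
k^2\leq9(\beta+3)\Big(\sum_{j\geq0}c_j^2+\sum_ic(Y_i)^2\Big).
\end{equation}

\subsection{The demand of a piece}

The next lemma assigns to each piece a \emph{demand}, which is essentially the area that it will be given.

\begin{lemma}\label{lem:demand}
For every $\Gamma\geq1$ there are a number $\Lambda\geq\Gamma^2$, with $\Lambda=O_{\beta,\Gamma}(L\ell)$, and a function $D$ on pieces, such that every piece $Y$ with $m$ vertices satisfies the following.
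\begin{itemize}
\item[(D1)] $\Lambda m\leq D(Y)\leq8\Lambda m$.
\item[(D2)] If $m\geq2$, then $D(Y)-\sum_iD(Y_i)\geq\Gamma k\sqrt{D(Y)}$.
\item[(D3)] If $Y$ is regular with imbalance $\eps$, then $\big|D(Y_i)/\sum_jD(Y_j)-1/4\big|\leq5\eps$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Set
$$K_0=40\Gamma^2,\qquad K_2=72(\beta+3)K_0,\qquad K_1=64K_2/\eps_0^2,\qquad K=40\beta K_1.$$
For an object $x$ of side $c$ with $m_x$ vertices, let
$$\varphi(x)=\begin{cases}2K\ell\, m_x&\text{if $x$ is closed},\\[2pt]
K\ell\,(2m_x-c^2)+K_1c^2\log(m_x/c^2)+K_2(c^2-c)&\text{if $x$ is a box}.\end{cases}$$
For a piece $Y$ with $m$ vertices, let
\begin{equation}\label{eq:U}
U(Y)=\sum_{x\in Y}\varphi(x)+\frac{K\ell}{L}\,m\log m-K_2\,c(Y)^2,\qquad D(Y)=L\,U(Y).
\end{equation}
Since $c^2\leq m_x$ and $\log m\leq L$, we have $K\ell m/2\leq U(Y)\leq4K\ell m$. This is (D1), with $\Lambda=K\ell L/2$.

For single boxes of a given side, $U$ is a function of the number of vertices, and its derivative lies between $0$ and $5K\ell$. The sizes of two quadrants of $Y$ differ by at most $\eps m/2$, so their values of $U$ differ by at most $5\eps K\ell m/2$. The sum of the four values is at least $K\ell m/2$. This gives (D3).

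To prove (D2), we show that
\begin{equation}\label{eq:gain}
U(Y)-\sum_iU(Y_i)\geq\frac{K\ell m}{40L}+K_0k^2.
\end{equation}
Multiplying by $L$ and using $a+b\geq2\sqrt{ab}$ and $D(Y)\leq4K\ell Lm$ then gives (D2).

We first bound from below the decrease of $\sum_x\varphi(x)$ when an operation is applied to an object of side $c$ inside $Y$.
\begin{itemize}
\item \emph{Splitting a box of imbalance $\eps$.} Let $z_i$ be four times the proportion of its vertices in the $i$th quadrant. The $z_i$ lie in $(0,4)$ and have mean 1. Using $z-1-\log z\geq(z-1)^2/8$ on this interval, we see that the decrease is
$$\frac{K_1c^2}{4}\sum_i(z_i-1-\log z_i)+K_2c\ \geq\ \frac{K_1c^2\eps^2}{32}+K_2c.$$
\item \emph{Erasing a box.} The decrease is at least $K\ell c^2$.
\item \emph{Opening a closed object.} We have $\log z\leq\ell+z/L$ for all $z>0$. So the decrease is at least
$$K\ell c^2-K_1(\ell c^2+m/L)-K_2c^2\ \geq\ Kc^2/2-K_1m/L.$$
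\end{itemize}
Every part has at most $0.95m$ vertices. Hence the second term of \eqref{eq:U} contributes at least $K\ell m/(20L)$ to the left side of \eqref{eq:gain}.

If $Y$ is regular, the third term of \eqref{eq:U} contributes nothing, since $c^2=4(c/2)^2$. The split contributes at least $2K_0(c^2\eps^2+1)\geq K_0k^2$, which proves \eqref{eq:gain}.

Suppose now that $Y$ is irregular. The terms $K_1m/L$ coming from the openings add up to at most $\beta K_1m/L\leq K\ell m/(40L)$. Let $g$ be the decrease of $\sum_x\varphi(x)$ in the first operation if $c_0>0$, and let $g=0$ otherwise. By \eqref{eq:cost} and the choice of $K_2$, it is enough to check that
$$g+\frac K2\sum_{j\geq1}c_j^2+K_2\sum_ic(Y_i)^2-K_2c(Y)^2\ \geq\ \frac{K_2}8\Big(\sum_{j\geq0}c_j^2+\sum_ic(Y_i)^2\Big).$$
Note that $c(Y)$ equals $0$ or $c_0$, so the inequality is clear if $c_0=0$. If the first box is terminal or has imbalance greater than $\eps_0$, then $g\geq2K_2c_0^2$ and it holds again.

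In the remaining case the first box is non-terminal, with imbalance at most $\eps_0$. As $Y$ is irregular, it contains other objects, so $c(Y)=0$. These objects have fewer than $0.1m$ vertices in total, while each quadrant of the box has between $0.22m$ and $0.26m$ vertices. So there is only one operation, and the part $Y_1$ is a single quadrant. Thus $c(Y_1)=c_0/2$, and half of the term $K_2c(Y_1)^2$ pays for $K_2c_0^2/8$.
\end{proof}

\subsection{Layouts and insertions}

In a \emph{layout} of a graph, the vertices are represented by pairwise disjoint horizontal segments of a grid, which may be single points. Each edge is represented by a grid path joining the segments of its ends. The \emph{congestion} is the maximum number of paths using one grid edge.

A layout of a box of side $c$ in the $w\times h$ grid \emph{has ports} if it comes with $4c$ additional paths, which count in the congestion. For $1\leq j\leq c$, one of them joins the $j$th vertex of the left column of the dyadic box to the point of height $\lceil jh/c\rceil$ on the left side of the grid. The three other sides are treated in the same way.

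\begin{lemma}\label{lem:insert}
Consider a layout of congestion at most $\gamma$ in the $w\times h$ grid, where $\gamma\geq4$. Keeping the congestion at most $\gamma$, we can
\begin{itemize}
\item[(a)] add an edge between two vertices, using two more columns and one more row;
\item[(b)] add a disjoint mesh of side $c$, using $c$ more rows and columns;
\item[(c)] if the graph is a box of side $c$, obtain a layout with ports in any grid of size at least $(w+12c)\times(h+12c)$.
\end{itemize}
\end{lemma}

\begin{proof}
We can insert a new row or column anywhere, stretching the paths and segments which cross it. No path runs along the new line. We can also insert a column which meets a given vertex, by placing it just after a column meeting its segment and extending this segment. For (a), insert such a column for each end of the edge, and connect the two columns along a new row. For (b), put the mesh in a new corner of the grid.

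For (c), insert a column meeting the appropriate vertex for each of the $4c$ paths. Surround the layout with margins of width at least $4c$, so as to reach the required size. Reserve for each path one line in each of the four margins. The path goes up its inserted column, follows its reserved lines until it faces its port, and then goes straight out to the port. No grid edge carries more than three of these paths, and they share no edge with the old ones.
\end{proof}

In particular, an operation on an object of side $c$ can be undone with $O_\beta(c)$ rows and columns.

\subsection{Bound on the grid size}

\begin{prop}\label{prop:layout}
There are constants $\gamma,\lambda,\Gamma$, depending only on $\beta$, such that the following holds for the function $D$ of Lemma~\ref{lem:demand}. Let $Y$ be a piece, and let $w,h$ be positive reals with $1/160\leq w/h\leq160$ and
\begin{equation}\label{eq:fit}
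\frac{D(Y)}{wh}+\lambda\,c(Y)\Big(\frac1w+\frac1h\Big)\leq1.
\end{equation}
Then $Y$ has a layout of congestion at most $\gamma$ in the $\lfloor w\rfloor\times\lfloor h\rfloor$ grid, with ports if $Y$ is a single box.
\end{prop}

The second term in \eqref{eq:fit} is a reserve. It is passed on almost unchanged when a regular piece is cut into quadrants, and it is spent when the rectangle has become too elongated.

\begin{proof}
By Lemma~\ref{lem:insert}, there is an integer $C_1=C_1(\beta)$ with the following property. Given a layout of the union of the parts of $Y$, we can recover a layout of $Y$, with ports if needed, using $C_1k$ more rows and columns if $Y$ is irregular, and $C_1c(Y)$ more if $Y$ is regular. We set $\lambda=15C_1$, and take $\Gamma$ large in terms of $\lambda$. The constant $\gamma\geq4$ is absolute, and is determined in Case~3. All constants in $O(\cdot)$ below are absolute.

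We use induction on the number $m$ of vertices of $Y$. We assume that $w\geq h$; otherwise the two directions exchange their roles. Write $D=D(Y)$ and $c=c(Y)$. By \eqref{eq:fit} we have $h\geq\sqrt{D/160}$, and $D\geq\Gamma^2m\geq\Gamma^2c^2$ by (D1). Hence $h\geq1$ and $c/h=O(1/\Gamma)$. In particular the case $m=1$ is trivial.

Let $m\geq2$, and define $\eta\in[0,1]$ by $\sum_iD(Y_i)=(1-\eta)D$. By (D2),
\begin{equation}\label{eq:small}
k/h=O(\eta/\Gamma).
\end{equation}
In each of the three cases below, we choose a number $\tau=O(\lambda/\Gamma)$, which we may assume is at most $1/100$. We cut a rectangle of size $(1-\tau)w\times(1-\tau)h$ into rectangles $w_i\times h_i$, with areas proportional to the demands $D(Y_i)$. Then
\begin{equation}\label{eq:share}
\frac{D(Y_i)}{w_ih_i}=\frac{1-\eta}{(1-\tau)^2}\cdot\frac D{wh}\leq(1-\eta)\frac D{wh}+3\tau.
\end{equation}
We check that each part satisfies the hypotheses of the proposition in its rectangle, and we assemble the layouts given by induction.

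\medskip\noindent\emph{Case 1: $Y$ is irregular.} Take $\tau=C_1k/h$. If there are two parts, cut the rectangle by a vertical line. By (D1), each part gets at least $1/160$ of the width, so the aspect ratios remain at most 160. Since $c(Y_i)\leq k$, the left side of \eqref{eq:fit} for $Y_i$ is at most
$$1-\eta+3\tau+O(\lambda k/h)=1-\eta+O(\lambda\eta/\Gamma)\leq1,$$
by \eqref{eq:share} and \eqref{eq:small}. Put the layouts of the parts side by side, and discard their ports. At least $C_1k$ rows and columns of the grid are still available, which is enough to recover $Y$.

\medskip\noindent\emph{Case 2: $Y$ is regular and $w\geq10h$.} Take $\tau=C_1c/h$, and cut the rectangle by three vertical lines. By (D3), each quadrant gets at least one fifth of the width, so the aspect ratios lie between 2 and 160. Each quadrant has side $c/2$, so the left side of \eqref{eq:fit} for it is at most
$$\frac D{wh}+3\tau+\frac{\lambda c}{2(1-\tau)}\Big(\frac5w+\frac1h\Big)\leq\frac D{wh}+(3C_1+0.8\lambda)\frac ch=\frac D{wh}+\frac{\lambda c}h\leq1.$$
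We conclude as in Case~1, using the $C_1c$ rows and columns which are still available.

\medskip\noindent\emph{Case 3: $Y$ is regular and $w<10h$.} Let $\eps$ be the imbalance of $Y$. Take $t=\lceil k\rceil=\lceil1+c\eps\rceil$ and $\tau=3t/h$. Cut the rectangle by a vertical line, and cut each side by a horizontal line, so that the quadrants keep their natural positions. By (D3) the aspect ratios are less than 20, and
\begin{equation}\label{eq:sides}
w_i=\frac w2\big(1+O(\eps+\tau)\big),\qquad h_i=\frac h2\big(1+O(\eps+\tau)\big).
\end{equation}
Since $c\leq h$, we have $c(\eps+\tau)=O(k)$. By \eqref{eq:small}, \eqref{eq:share} and \eqref{eq:sides}, the left side of \eqref{eq:fit} for $Y_i$ exceeds the one for $Y$ by at most
$$-\eta\,\frac D{wh}+O(\lambda\eta/\Gamma).$$
If $D/(wh)\geq1/2$, this is not positive. Otherwise it is at most $1/4$, while the left side for $Y$ is at most $1/2+2\lambda c/h\leq3/4$. So each quadrant has a layout with ports.

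Stack the two left layouts, leaving $t$ empty columns on their left and $t$ empty rows below them. Leave $t$ empty columns on their right, and then stack the two right layouts in the same way. At least $t$ rows remain empty at the top of the grid, and at least $t$ columns at its right. Two stacked layouts have the same width, so their facing ports are aligned, and we join them by single grid edges.

It remains to draw five families of $c$ connections. One family joins the left quadrants to the right quadrants. The other four join the outer ports of the quadrants to the ports of $Y$. Each family has its own \emph{channel} of $t$ empty columns or rows, which spans the whole grid.

Consider a vertical channel; the horizontal ones are similar. By \eqref{eq:sides}, both ends of the $j$th connection are at height $jh/c+O(\eps h+t)$. We route it horizontally to the column of the channel numbered $j$ modulo $t$, then vertically, then horizontally. The ends on either side have distinct heights, so a horizontal grid edge is used at most twice. A vertical grid edge at a given height can only be used by connections whose indices lie in an interval of length $O(\eps c+t)=O(t)$. One index in every $t$ is assigned to its column, so it is used $O(1)$ times.

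The five families thus have congestion bounded by an absolute constant, which we take as $\gamma$. They use no grid edge inside the four layouts. This gives the required layout of $Y$.
\end{proof}

We now apply Proposition~\ref{prop:layout} to the closed object $\cN$, with $w=h=\sqrt{D(\cN)}$. By (D1), the grid has area $O_\beta(NL\ell)$. Replace each segment by its left end, and extend the incident paths along the segment. The segments are disjoint and the degrees are at most $\beta$, so we obtain an embedding of congestion at most $\gamma+\beta$. This proves Theorem~\ref{thm:drawing}, and hence Theorem~\ref{thm:main}.

\section{Additional remarks}\label{sec:remarks}

\subsection{Non-planar graphs}

Let $\mathrm{cr}(G)$ be the crossing number of a graph $G$ with $n$ vertices, and let $q=n+\mathrm{cr}(G)$. Every orthogonal drawing of $G$ has area at least $q$. Planarization and the bound of Leiserson and Valiant give area $O(q\log^2q)$, which we can now improve.

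\begin{cor}
Every simple graph $G$ with $n\geq16$ vertices and maximum degree at most 4 has an orthogonal drawing of area $O(q\log q\log\log q)$. In particular, the area is $O_H(n\log n\log\log n)$ if $G$ excludes a fixed graph $H$ as a minor.
\end{cor}

\begin{proof}
In an optimal drawing of $G$, replace each crossing by a vertex, and subdivide all edges. This gives a simple planar graph of maximum degree at most 4 with $O(q)$ vertices, in which $G$ embeds with congestion 1. Now apply Theorems~\ref{thm:embedding} and~\ref{thm:drawing} and Lemma~\ref{lem:scaling}. For the second claim, Wood and Telle \cite{WT} proved that graphs of bounded degree with a fixed excluded minor have crossing number $O(n)$.
\end{proof}

\subsection{The remaining gap}

Theorem~\ref{thm:embedding} loses only a constant factor. The factor $\log\log n$ enters at one place in Lemma~\ref{lem:demand}. When a mesh of side $c$ carrying $m$ vertices is opened, the term $c^2\log(m/c^2)$ is set aside to pay for its future imbalances, and we bound it by $c^2\log L+m/L$. To remove the factor, it would be natural to let the mismatches at different scales compensate each other, instead of routing each of them in its own channel. We have not achieved this. Whether area $O(n\log n)$ always suffices remains open.

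\end{document}
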